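# The Sample Complexity of Adaptive Convex Minimization

Claude

*Autonomous unpublished manuscript*

## Abstract

One Lipschitz convex learning problem can be solved to excess population risk $\alpha$ from $O(1/\alpha^2)$ samples, in any dimension. In practice a sample serves many such problems, each chosen after the earlier solutions have been seen. Bassily et al. (STOC 2016) showed that $\tilde O(\sqrt{dk}/\alpha^2)$ samples suffice for $k$ adaptively chosen problems in dimension $d$, and left the optimal bound open.

We determine that bound up to logarithmic factors. It is
$$\frac1{\alpha^2}+\min\left\{\frac{k}{\alpha^2},\ \frac{\sqrt{dk}}{\alpha}\right\}.$$
Our mechanism runs in polynomial time. It builds on Ullman's method (PODS 2015) of turning a convex minimization query into a linear query through a first-order certificate. We merge such certificates recursively, so that very few of them have to be evaluated accurately. Our lower bound applies to all mechanisms, and shows that in high dimension samples essentially cannot be reused.

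## 1 Introduction

Consider an unknown population $P$ over a universe $\mathcal X$, and a mechanism that holds $n$ independent draws from it. An analyst who wants to fit a model submits a *convex minimization (CM) query*. This consists of a convex set $\Theta$ in the unit ball of $\mathbb R^d$ and a loss $\ell(\theta;x)$ that is convex and $1$-Lipschitz in $\theta$. The mechanism must return $\hat\theta\in\Theta$ with
$$\mathbb E_{x\sim P}\,\ell(\hat\theta;x)\le \min_{\theta\in\Theta}\mathbb E_{x\sim P}\,\ell(\theta;x)+\alpha .$$
Logistic regression and support vector machines with bounded features are examples.

After seeing $\hat\theta$, the analyst may change the features or the loss and ask again. Later queries then depend on the sample, and the classical generalization bounds no longer apply. This is the problem of *adaptive data analysis* [DFH+15a, HU14].

Two general approaches are known for $k$ CM queries. Running stochastic gradient descent on fresh data for each query uses $O(k\log k/\alpha^2)$ samples [Zin03, CCG04]. Answering with differential privacy uses $\tilde O(\sqrt{dk}/\alpha^2)$ samples [BNS+16]. The known lower bounds concern scalar queries [HU14, SU15, LT24]. They leave open the right dependence on $\alpha$, and also whether any dependence on $d$ is needed to beat fresh data. We answer both questions.

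### 1.1 Our Results

Let
$$N(k,d,\alpha)=\frac1{\alpha^2}+\min\left\{\frac{k}{\alpha^2},\frac{\sqrt{dk}}{\alpha}\right\}.$$

**Theorem 1.1.** *Let $k,d\ge1$, $0<\alpha\le1/100$ and $0<\beta\le1/2$.*

1. *Over any universe, there is a mechanism that is $(\alpha,\beta)$-accurate for $k$ adaptive CM queries in dimension $d$ given $N(k,d,\alpha)\cdot\mathrm{polylog}(k/\alpha\beta)$ samples.*
2. *There is a finite universe over which every $(\alpha,1/10)$-accurate mechanism needs $\Omega(N(k,d,\alpha))$ samples. This holds even for linear losses and computationally unbounded mechanisms.*

| Dimension | Earlier upper bound | Optimal bound |
|---|---|---|
| $d\le 1/(k\alpha^2)$ | $\min\{k,\sqrt{dk}\}/\alpha^2$ | $1/\alpha^2$ |
| $1/(k\alpha^2)\le d\le k/\alpha^2$ | $\min\{k,\sqrt{dk}\}/\alpha^2$ | $\sqrt{dk}/\alpha$ |
| $d\ge k/\alpha^2$ | $k/\alpha^2$ | $k/\alpha^2$ |

*Table 1. Samples needed for $k$ adaptive CM queries, omitting logarithmic factors.*

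In the first regime, $k$ adaptive problems cost about as much as one. In the last, no mechanism substantially beats using fresh data for every problem. Section 6 gives the corresponding tight bound for strongly convex losses.

### 1.2 Techniques

We start from Ullman's extension [Ull15] of private multiplicative weights [HR10]. That framework detects errors with the sparse vector algorithm and repairs them with a multiplicative update. The update needs a *linear* query as evidence. Ullman observed that a CM query supplies one, namely $x\mapsto\langle\theta'-\theta,\nabla\ell(\theta;x)\rangle$. By convexity, the mean of this linear query controls the gap in loss between $\theta$ and $\theta'$.

For linear queries, $K$ answers with tolerance $\tau$ can be obtained from $\tilde O(\sqrt K/\tau+1/\tau^2)$ samples (Theorem 3.1). So it is natural to charge $1/\tau^2$ for each linear query, and to charge $d/\tau^2$ for estimating a $d$-dimensional gradient. To prove Theorem 1.1 we must solve a CM query with total charge $\tilde O(d/\alpha^2)$. This pays for only polylogarithmically many gradients of accuracy $\alpha$.

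Known reductions to linear queries [FGV17] need many more. Gradient descent uses $\alpha^{-2}$ such gradients, and cutting-plane methods use $\tilde O(d)$. Stochastic gradient descent gets by with crude gradients, but only because they are unbiased. The errors in our answers may be biased in any direction.

Our solution rests on the fact that an average of first-order certificates is still one vector-valued linear query. We arrange $O(\alpha^{-2})$ gradient steps in a binary tree. A subtree with $2^j$ leaves returns its averaged certificate, and we evaluate that certificate to accuracy about $2^{-j/2}$. Every level of the tree then has the same total charge. To handle the bias, we shorten the step by a factor of $1-1/O(\log(1/\alpha))$ at each level. This leaves a negative quadratic term that absorbs an error in any direction.

For the lower bound, one linear loss encodes many fingerprinting games played in parallel. An accurate answer must make progress in a constant fraction of them. Each game burns samples at a rate set by its share of the dimension.

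### 1.3 Connection to Earlier Work

Ullman [Ull15] studies privacy and accuracy on a fixed dataset. Combining his algorithm with a transfer theorem gives population guarantees over small universes [BNS+16]. Our bounds place no restriction on the universe.

For scalar linear queries, Steinke and Ullman [SU15] proved an $\Omega(\sqrt K/\tau)$ lower bound. Nissim et al. [NSS+18] proved $\Omega(\sqrt K/\tau^2)$ for mechanisms that are also accurate on their sample. Gribelyuk et al. [GLL+26] study whether the former bound can be matched. **We claim no priority for the scalar upper bound, Theorem 3.1.** It is a tool here, and we prove it to keep the paper self-contained.

Our contributions are the reduction in Section 3 and the lower bound in Section 5. Even with Theorem 3.1, the earlier reductions give only $\tilde O(\alpha^{-2}+\min\{\sqrt{dk}/\alpha^2,\ d\sqrt k/\alpha\})$ samples. When $d=k=\alpha^{-2}$, every earlier route therefore needs about $\alpha^{-4}$ samples, and ours needs about $\alpha^{-3}$.

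We borrow several ingredients.

- Averaged gradients serve as accuracy certificates in [NOR10].
- Binary trees of gradient sums appear in private online learning [ST13], following [DNPR10]. There the errors are independent noise.
- We remove constraints as in [CO18], and reduce vector queries to scalar ones as in [FGV17].
- Section 4 uses the reusable holdout [DFH+15b] and the posterior view of privacy [RRST16, JLN+20].
- Section 5 uses the pads and accusations of [HU14, SU15], a fingerprinting identity in the style of [DSS+15], and composition over blocks [BUV14].

The closest lower bound is that of Lyu and Talwar [LT24], who attack with batches of scalar queries. Their mechanism must answer every query in a batch, whereas ours need only return a good direction.

## 2 Preliminaries

### 2.1 Populations and Differential Privacy

For a function $q$ on $\mathcal X$, write $q(P)=\mathbb E_{x\sim P}\,q(x)$. All functions are measurable, and $\|\cdot\|$ is the Euclidean norm.

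An algorithm $\mathcal A$ is *$(\varepsilon,\delta)$-differentially private* if
$$\Pr[\mathcal A(S)\in E]\le e^\varepsilon\Pr[\mathcal A(S')\in E]+\delta$$
for all events $E$ and all samples $S,S'$ that differ in one entry. We use three standard facts [DRV10, DR14].

- **Laplace mechanism.** If a statistic changes by at most $s$ when one entry changes, then adding $\mathrm{Lap}(s/\varepsilon_0)$ to it is $(\varepsilon_0,0)$-private.
- **Sparse vector.** AboveThreshold adds $\mathrm{Lap}(2s/\varepsilon_0)$ to a threshold once. It adds fresh $\mathrm{Lap}(4s/\varepsilon_0)$ noise to each of a sequence of such statistics, and stops at the first one that exceeds the noisy threshold. Its stopping time is $(\varepsilon_0,0)$-private.
- **Composition.** For $\varepsilon\le1$ and $\delta\le1/2$, an adaptive composition of $T$ algorithms that are $(\varepsilon/\sqrt{8T\ln(2/\delta)},0)$-private is $(\varepsilon,\delta)$-private.

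### 2.2 Queries and Accuracy

A *linear query* is a function $q:\mathcal X\to[-1,1]$. The error of an answer $a$ is $|a-q(P)|$.

A *CM query* is a nonempty closed convex subset $\Theta$ of the unit ball, together with a convex loss whose subgradients satisfy $\|\nabla\ell(\theta;x)\|\le1$. Write $F(\theta)=\mathbb E_{x\sim P}\,\ell(\theta;x)$. The error of an answer $\theta\in\Theta$ is $F(\theta)-\min_\Theta F$.

**Definition 2.1 (Accuracy).** An analyst chooses $P$, and the mechanism receives $n$ independent draws from $P$. The analyst then asks $k$ queries, each of which may depend on $P$ and on the earlier answers. The mechanism is *$(\alpha,\beta)$-accurate* if, for every randomized analyst, all $k$ errors are at most $\alpha$ with probability at least $1-\beta$.

## 3 Recursive Certificates for CM Queries

### 3.1 A Mechanism for Linear Queries

In this section we use the following mechanism as a black box. Section 4 constructs it.

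**Theorem 3.1.** *Let $K\ge1$, $0<\tau,\beta\le1/2$ and $\Lambda=\log(2K/\tau\beta)$. There is a mechanism that is $(\tau,\beta)$-accurate for $K$ adaptive linear queries given*
$$O\left(\Lambda^{7/2}\frac{\sqrt K}{\tau}+\frac{\Lambda^5}{\tau^2}\right)$$
*samples.*

### 3.2 The Algorithm

Set
$$J=\left\lceil\log_2\frac{32}{\alpha^2}\right\rceil,\qquad \gamma=\frac1{2J},\qquad h_j=\frac\alpha8\big(2(1-\gamma)\big)^j,\qquad \tau_j=\frac{2^{-j/2}}{J},$$
and define $\lambda$ by $\lambda^2=8\ln\big(128k2^J/(\beta\tau_J^2)\big)$.

Let $d'<2d$ be the least power of two that is at least $d$, and pad vectors with zeros to length $d'$. Let $H$ be a $d'\times d'$ Hadamard matrix, so that its entries are $\pm1$ and $H^\top H=d'I$.

> **Algorithm 1.** For $j=0,\dots,J-1$, start a copy $\mathcal M_j$ of the mechanism in Theorem 3.1 on its own sample. Give it $K_j=d'k2^{J-j-1}$ queries, tolerance $\tau_j/(2\lambda)$, and failure probability $\beta/(2J)$.
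>
> To answer a CM query, compute $(\theta,g)=\mathsf{Certify}(J,0)$ and output $\theta$.
>
> $\mathsf{Certify}(0,z)$:
> 1. Let $\theta$ be the projection of $z$ onto $\Theta$.
> 2. Let $\nu=(z-\theta)/\|z-\theta\|$, or $\nu=0$ if $z\in\Theta$.
> 3. Return $\theta$ and the function $g(x)=\nabla\ell(\theta;x)+\nu$.
>
> $\mathsf{Certify}(j+1,z)$:
> 1. Let $(\theta_1,g_1)=\mathsf{Certify}(j,z)$.
> 2. Let $y=\mathsf{Mean}_j(g_1)$.
> 3. Let $(\theta_2,g_2)=\mathsf{Certify}(j,\ z-(1-\gamma)h_jy)$.
> 4. Return $\big((\theta_1+\theta_2)/2,\ (g_1+g_2)/2\big)$.
>
> $\mathsf{Mean}_j(g)$:
> 1. Draw a diagonal matrix $\Xi$ of fresh random signs, and let $f(x)=H\Xi g(x)$.
> 2. For each $r\in[d']$, ask $\mathcal M_j$ the query $f_r(x)/\lambda$, clipped to $[-1,1]$. Call the answer $a_r$.
> 3. Return the first $d$ coordinates of $\lambda\,\Xi H^\top a/d'$.

Every returned pair satisfies $\theta\in\Theta$ and $\|g(x)\|\le2$ for all $x$. One CM query makes $2^{J-j-1}$ calls to $\mathsf{Mean}_j$, so $\mathcal M_j$ receives $K_j$ queries in total.

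### 3.3 Accuracy Analysis

We first isolate the only probabilistic event that we need.

**Claim 3.2.** *With probability at least $1-\beta$, every call satisfies*
$$\|\mathsf{Mean}_j(g)-g(P)\|\le\tau_j.\tag{1}$$

*Proof.* Fix $j$. The real analyst, the recursion and the other copies together form an analyst for $\mathcal M_j$, and they see its sample only through its answers. Hence all answers of all copies meet their tolerances with probability at least $1-\beta/2$.

Now consider one call. The function $g$ is fixed before $\Xi$ is drawn. For each $x$, Hoeffding's inequality gives $\Pr_\Xi[|f_r(x)|>t]\le2e^{-t^2/8}$. Clipping changes $f_r(P)$ by at most $b_r=\mathbb E_x(|f_r(x)|-\lambda)_+$, and
$$\mathbb E_\Xi\, b_r^2\le\int_0^\infty4t\,e^{-(\lambda+t)^2/8}\,dt\le16e^{-\lambda^2/8}.$$
By Markov's inequality, $\frac1{d'}\sum_rb_r^2\le\tau_j^2/4$ except with probability $64e^{-\lambda^2/8}/\tau_j^2\le\beta/(2k2^J)$. There are at most $k2^J$ calls, so this holds for all of them with probability at least $1-\beta/2$.

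When both events hold, the error of a call is at most $\|\lambda a-f(P)\|/\sqrt{d'}\le\tau_j/2+\tau_j/2$. ∎

The rest of the analysis is deterministic. It assumes nothing about the errors in (1) beyond their size.

**Definition 3.3.** A pair $(\theta,g)$ is a *$(z,h,\kappa)$-certificate* if, for every $u\in\Theta$,
$$F(\theta)-F(u)\le\langle g(P),z-u\rangle-\frac h2\|g(P)\|^2+\kappa.\tag{2}$$

**Claim 3.4.** *$\mathsf{Certify}(0,z)$ returns a $(z,h_0,\alpha/4)$-certificate.*

*Proof.* Let $G=\mathbb E_x\nabla\ell(\theta;x)$, so that $\|G\|\le1$. Since $\theta$ is the projection of $z$, we have $\langle\nu,\theta-u\rangle\ge0$, and hence $\langle\nu,z-u\rangle\ge\|z-\theta\|$. By convexity,
$$F(\theta)-F(u)\le\langle G,\theta-u\rangle\le\langle G,z-u\rangle+\|z-\theta\|\le\langle g(P),z-u\rangle.$$
Finally, $\frac{h_0}2\|g(P)\|^2\le2h_0=\alpha/4$. ∎

The next claim is the main step. Two certificates merge into one of almost twice the strength, at a price that is *quadratic* in the estimation error.

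**Claim 3.5.** *Let $h'=(1-\gamma)h$. Suppose that $(\theta_1,g_1)$ is a $(z,h,\kappa)$-certificate and that $\|y-g_1(P)\|\le\tau$. Suppose that $(\theta_2,g_2)$ is a $(z-h'y,h,\kappa)$-certificate. Then their average is a $\big(z,\ 2h',\ \kappa+h\tau^2/(4\gamma)\big)$-certificate.*

*Proof.* Write $G_i=g_i(P)$, $\bar G=(G_1+G_2)/2$ and $y=G_1+e$. Average the two instances of (2) and use the convexity of $F$:
$$F\Big(\frac{\theta_1+\theta_2}2\Big)-F(u)\le\langle\bar G,z-u\rangle-\frac{h'}2\langle G_2,G_1+e\rangle-\frac h4\big(\|G_1\|^2+\|G_2\|^2\big)+\kappa.$$
Split $h=h'+\gamma h$ in the third term. The part with $h'$ completes a square:
$$-\frac{h'}2\langle G_2,G_1\rangle-\frac{h'}4\big(\|G_1\|^2+\|G_2\|^2\big)=-h'\|\bar G\|^2.$$
The part with $\gamma h$ absorbs the error:
$$-\frac{h'}2\langle G_2,e\rangle-\frac{\gamma h}4\big(\|G_1\|^2+\|G_2\|^2\big)\le\frac{h\tau}2\|G_2\|-\frac{\gamma h}4\|G_2\|^2\le\frac{h\tau^2}{4\gamma}.$$
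Adding these gives (2) with the stated parameters. ∎

**Claim 3.6.** *If (1) holds for every call, then every answer has error at most $\alpha$.*

*Proof.* We have $h_{j+1}=2(1-\gamma)h_j$ and $h_j\tau_j^2/(4\gamma)\le\alpha/(16J)$. By induction using Claims 3.4 and 3.5, $\mathsf{Certify}(j,z)$ returns a $\big(z,h_j,\frac\alpha4+\frac{j\alpha}{16J}\big)$-certificate.

Since $(1-\gamma)^J\ge1/2$, we have $h_J\ge2/\alpha$. Take $j=J$ and $z=0$ in (2), and maximize the right side over $g(P)$. For every $u\in\Theta$ this gives
$$F(\theta)-F(u)\le\frac{\|u\|^2}{2h_J}+\frac{5\alpha}{16}\le\alpha.\qquad∎$$

**Theorem 3.7.** *Let $\Lambda=\log(2dk/\alpha\beta)$. Algorithm 1 is $(\alpha,\beta)$-accurate for $k$ CM queries given*
$$O\left(\Lambda^6\frac{\sqrt{dk}}\alpha+\frac{\Lambda^8}{\alpha^2}\right)$$
*samples.*

*Proof.* Accuracy follows from Claims 3.2 and 3.6. We have $J,\lambda^2=O(\Lambda)$ and $2^J=O(\alpha^{-2})$. By Theorem 3.1, the copy $\mathcal M_j$ needs
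$$O\Big(\Lambda^{7/2}\sqrt{dk2^{J-j}}\cdot\lambda J2^{j/2}+\Lambda^5\lambda^2J^22^j\Big)=O\Big(\Lambda^5\frac{\sqrt{dk}}\alpha+\Lambda^82^j\Big)$$
samples. Sum over $j<J$. ∎

Part 1 of Theorem 1.1 follows. If $d\le k/\alpha^2$, use Algorithm 1. Otherwise, run projected stochastic gradient descent on $O(\log(k/\beta)/\alpha^2)$ fresh samples for each query [Zin03, CCG04].

## 4 Multiplicative Weights for Linear Queries

We now prove Theorem 3.1. The mechanism keeps a sequence of samples, each with its own weights. The first sample proposes an answer and the others check it. A disagreement between consecutive samples is linear evidence for a multiplicative update to both.

### 4.1 The Algorithm

Set $L=\max\{1,\lceil\log_2K\rceil\}$ and $\Delta=\tau/(8L+3)$. For $0\le j\le L$, set
$$T_j=2^{L-j},\qquad\varepsilon_j=2^{-j/2}\varepsilon_*,\qquad\text{where}\quad\varepsilon_*^2=\min\left\{\frac1{16},\frac{2^L\Delta^2}{28(L+1)}\right\}.$$
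Finally, set
$$\delta=\frac{\beta\varepsilon_L\Delta}{64(L+1)},\qquad\eta=\frac{\varepsilon_*}{\sqrt{16\cdot2^L\ln(2/\delta)}},\qquad m=\left\lceil\frac{32}{\Delta}\Big(\frac1\eta+\frac1\Delta\Big)\ln\frac{2^{L+3}(L+1)}\beta\right\rceil.$$

Level $j$ holds an independent sample $S_j$ of size $m$ and a weight function $w_j:\mathcal X\to(0,2]$, initially equal to $1$. Its estimate of a query is
$$e_j(q)=\frac1m\sum_{x\in S_j}w_j(x)q(x).$$
For a fixed $w_j$, this changes by at most $4/m$ when one entry of $S_j$ changes.

> **Algorithm 2.** Each level $j\ge1$ runs an $(\eta,0)$-private AboveThreshold with threshold $8j\Delta$, and restarts it whenever it stops. On query $q$:
>
> 1. Let $a$ be $e_0(q)+\mathrm{Lap}(4/(m\eta))$, rounded to the nearest multiple of $\Delta$.
> 2. For $j=1,\dots,L$ and $s\in\{+1,-1\}$, give $s(e_j(q)-a)$ to level $j$'s AboveThreshold. If it stops, we say that level $j$ *objects*, and we do the following.
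>    - Set $w_{j-1}\leftarrow\min\{2,\ w_{j-1}e^{\Delta sq}\}$ and $w_j\leftarrow\min\{2,\ w_je^{-\Delta sq/2}\}$.
>    - If this is level $j$'s $T_j$-th objection, *abort* and answer $0$ from now on. Otherwise return to step 1.
> 3. If no level objects, output $a$.

There are fewer than $2^L$ objections in total, so step 1 runs fewer than $2^{L+1}$ times.

### 4.2 Privacy Analysis

Fix a level $j$. Condition on the analyst's coins, the other samples, and the noise used at the other levels. Let $Z_j$ list the outputs of the private subroutines run on $S_j$. Its range is countable, and it determines every query and every weight function.

**Claim 4.1.** *$Z_j$ is $(\varepsilon_j,\delta)$-differentially private in $S_j$.*

*Proof.* Level $j$ runs at most $2T_j$ subroutines, one after another. The statistics given to each are determined by the earlier outputs. Each subroutine is $(\eta,0)$-private, and $\eta=\varepsilon_j/\sqrt{16T_j\ln(2/\delta)}$. Apply composition. ∎

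Here $\varepsilon_j$ may be much larger than $\tau$, so the empirical means need not be accurate. However, privacy guarantees that a mild reweighting of the sample is accurate.

**Lemma 4.2.** *Let $0<\varepsilon\le1/4$ and $S=(x_1,\dots,x_m)\sim P^m$. Let $Z$ be an $(\varepsilon,\delta)$-private output with countable range that determines at most $K$ linear queries. Then there are random weights $v_i\in[e^{-2\varepsilon},e^{2\varepsilon}]$ such that, except with probability $2Ke^{-m\Delta^2/32}+16\delta/(\varepsilon\Delta)$, each of these queries satisfies*
$$\Big|\frac1m\sum_iv_iq(x_i)-q(P)\Big|\le\Delta.$$

*Proof.* Let $p$ be the law of $Z$ given $x_{<i}$ and $x_i=x$. Let $p'$ be its law given only $x_{<i}$. Put $r_i(x)=p(Z)/p'(Z)$. By Bayes' rule, $r_i$ is the density of $x_i$ with respect to $P$, given $(Z,x_{<i})$.

Call $x$ *bad* if $r_i(x)\notin[e^{-2\varepsilon},e^{2\varepsilon}]$. Set $v_i=1$ if $x_i$ is bad, and $v_i=1/r_i(x_i)$ otherwise. Then
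$$\big|\mathbb E[v_iq(x_i)\mid Z,x_{<i}]-q(P)\big|\le b_i:=\int_{\rm bad}(r_i+1)\,dP.$$

The laws $p$ and $p'$ are averages over coupled pairs of adjacent samples, so they satisfy the privacy inequality in both directions. For $E=\{z:p(z)>e^{2\varepsilon}p'(z)\}$, this gives $p(E)\le e^{-\varepsilon}p(E)+\delta$. Hence $p'(E)\le p(E)\le2\delta/\varepsilon$. The same holds with $p$ and $p'$ exchanged. Averaging over $x_{<i}$ and $x\sim P$ gives $\mathbb E\,b_i\le8\delta/\varepsilon$. So $\frac1m\sum_ib_i\le\Delta/2$ except with probability $16\delta/(\varepsilon\Delta)$.

Now condition on $Z$, which fixes the queries. The term $v_iq(x_i)$ lies in $[-2,2]$ and depends only on $x_{\le i}$. By Azuma's inequality, the average of these terms is within $\Delta/2$ of the average of their conditional means, except with probability $2e^{-m\Delta^2/32}$. A union bound over the queries completes the proof. ∎

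### 4.3 Accuracy Analysis

Apply Lemma 4.2 at each level $j$ to obtain weights $v_{j,i}$. Write $e_j^*(q)$ for the estimate from $S_j$ with these weights.

**Claim 4.3.** *With probability at least $1-\beta$, both of the following hold.*

- *(a) Every Laplace variable drawn has magnitude at most $\Delta/2$.*
- *(b) $|e_j^*(q)-q(P)|\le\Delta$ for every level $j$ and every query $q$ asked.*

*Proof.* At most $2^{L+2}(L+1)$ Laplace variables are drawn, and each has scale at most $16/(m\eta)$. By the choice of $m$, (a) fails with probability at most $\beta/2$. By Lemma 4.2 and the choices of $m$ and $\delta$, (b) fails at each level with probability at most $\beta/(2(L+1))$. ∎

Assume (a) and (b) from now on. Writing $x_{j,i}$ for the entries of $S_j$, define
$$\Phi_j=\frac1m\sum_i\Big(v_{j,i}\ln\frac{v_{j,i}}{w_j(x_{j,i})}-v_{j,i}+w_j(x_{j,i})\Big)\ge0,\qquad\Psi=\sum_{j=0}^L2^j\Phi_j.$$

**Claim 4.4.** *An objection by level $j$ decreases $\Psi$ by at least $2^{j-1}\Delta^2$.*

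*Proof.* Let $u=sq$. By (a), the objection implies $s(e_j(q)-a)\ge(8j-1)\Delta$. Level $j-1$ has just proposed or accepted $a$, so $s(e_{j-1}(q)-a)\le(8j-7)\Delta$. Thus $e_j(u)-e_{j-1}(u)\ge6\Delta$. By (b), $e_j^*(u)-e_{j-1}^*(u)\le2\Delta$.

Suppose we multiply $w_l$ by $e^{cu}$, where $|c|\le1$. Since $e^t\le1+t+t^2$ for $|t|\le1$, and $w_l\le2$, this increases $\Phi_l$ by at most $c\,(e_l(u)-e_l^*(u))+2c^2$. Capping the weights at $2$ cannot increase $\Phi_l$, because $v_{l,i}\le2$.

Apply this with $(l,c)=(j-1,\Delta)$ and with $(l,c)=(j,-\Delta/2)$. The change in $\Psi$ is at most
$$2^{j-1}\Big[\Delta\big(e_{j-1}(u)-e_j(u)\big)+\Delta\big(e_j^*(u)-e_{j-1}^*(u)\big)+3\Delta^2\Big]\le-2^{j-1}\Delta^2.\qquad∎$$

**Claim 4.5.** *The algorithm does not abort, and every answer has error at most $\tau$.*

*Proof.* We have $|v_{j,i}-1|\le2.6\,\varepsilon_j$, and $v\ln v-v+1\le(v-1)^2$ for all $v>0$. So initially
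$$\Psi\le7(L+1)\varepsilon_*^2\le2^{L-2}\Delta^2.$$
An abort at level $j$ would require a total decrease of $T_j2^{j-1}\Delta^2=2^{L-1}\Delta^2$. This is impossible, since $\Psi\ge0$.

Since $T_L=1$, level $L$ never objects, and $w_L$ remains equal to $1$. Hence $|e_L(q)-e_L^*(q)|\le2.6\,\varepsilon_L\le\Delta$. Every answer $a$ was accepted by level $L$, so
$$|a-q(P)|\le(8L+1)\Delta+\Delta+\Delta=\tau.\qquad∎$$

To count samples, note that $L$ and $\ln(2/\delta)$ are $O(\Lambda)$, and that $1/\Delta=O(\Lambda/\tau)$. Also $1/\eta=O\big(\sqrt\Lambda\,(\sqrt K+\sqrt L/\Delta)\big)$. Therefore $(L+1)m=O(\Lambda^{7/2}\sqrt K/\tau+\Lambda^5/\tau^2)$, which proves Theorem 3.1.

## 5 The Lower Bound

All queries in this section take $\Theta$ to be the unit ball and have the form $\ell(\theta;x)=-\langle\theta,v(x)\rangle$, where $\|v(x)\|\le1$. The error of an answer $\theta$ is then $\|v(P)\|-\langle\theta,v(P)\rangle$.

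The term $1/\alpha^2$ is classical. Let $v(x)$ be plus or minus the first basis vector, with mean $\pm2\alpha$ in that coordinate. An accurate answer identifies the sign of the mean, and this takes $\Omega(1/\alpha^2)$ samples. It remains to prove the second term, and we may assume that $n\le k/\alpha^2$.

### 5.1 The Attack

Set
$$\rho=100\alpha,\qquad B=\min\{d,\lfloor\rho^{-2}\rfloor\},\qquad D=\lfloor d/B\rfloor,\qquad\pi=\rho\sqrt B\le1.$$
We use $BD$ of the coordinates, divided into $B$ blocks of size $D$. Each block has $M=10^4\lceil k/\alpha^2\rceil$ *users*. The universe consists of a dummy point and all pairs $(u,r)$, where $u$ is a user and $r=(r^1,\dots,r^k)\in(\{\pm1\}^D)^k$.

> **The analyst.** Give each user $u$ a uniformly random pad $r_u$. Let $P$ put mass $1-\pi$ on the dummy, and spread mass $\pi$ evenly over the points $(u,r_u)$. Every user starts *active*, with score $0$. In round $t=1,\dots,k$:
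>
> 1. Draw $p=(p_1,\dots,p_B)$ uniformly from $([-1,1]^D)^B$. For each user $u$ in block $b$, draw $c_u\in\{\pm1\}^D$ with independent coordinates and mean $p_b$.
> 2. For an active user $u$ in block $b$, let $v(u,r)$ equal $(c_u\odot r_u^t\odot r^t)/\sqrt D$ on block $b$ and zero elsewhere. Here $\odot$ is the coordinatewise product. Let $v$ vanish on inactive users and on the dummy.
> 3. Ask the query $v$ and receive $\theta$. Let $\tilde\theta_b=\theta_b$ if $\|\theta_b\|\le20/\sqrt B$, and let $\tilde\theta_b=0$ otherwise.
> 4. For each active user $u$ in block $b$, add $\langle\tilde\theta_b,c_u-p_b\rangle$ to its score. Deactivate $u$ if its score exceeds $100\sqrt{k/B}$.

Let $S$ be the set of users in the mechanism's sample, so that $\mathbb E|S|\le n\pi$. The query reveals only the active set and the products $c_u\odot r_u^t$ of active users.

For $u\notin S$, these products are uniform and independent of the round's $p$ and $c$. Condition on them, on the sample, on the mechanism's coins and on the earlier rounds. Then **$\theta$ is a function only of the vectors $c_u$ of the active users in $S$**.

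### 5.2 Analysis

Assume that the mechanism is $(\alpha,1/10)$-accurate.

**Claim 5.1.** *The expected fraction of users that are ever deactivated is at most $2\cdot10^{-4}$.*

*Proof.* Condition on $S$. The score of a user $u\notin S$ in block $b$ is a martingale, and its increment in each round has conditional variance at most $\|\theta_b\|^2$. By Kolmogorov's maximal inequality, $u$ is deactivated with probability at most
$$\frac{B}{10^4k}\ \mathbb E\sum_{t}\|\theta_b^t\|^2.$$
Since $\sum_b\|\theta_b^t\|^2\le1$, the average of this bound over the blocks is at most $10^{-4}$. The sampled users make up at most a further $n/(BM)\le10^{-4}$ fraction. ∎

**Claim 5.2.** *In every round, $\mathbb E\langle\tilde\theta,p\rangle\ge\sqrt{BD}/5$.*

*Proof.* Let $\mu=v(P)$ and $\mu^*=\rho\,p/\sqrt{BD}$. In each block, both vectors have norm at most $\rho/\sqrt B$. Let $f_b$ be the fraction of block $b$ that is inactive. The vectors $c_u$ are drawn after the active set is fixed, so Claim 5.1 gives
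$$\mathbb E\|\mu-\mu^*\|^2\le\frac{\rho^2}B\sum_b\Big(\mathbb Ef_b^2+\frac1M\Big)\le\Big(\frac\rho{50}\Big)^2.$$

We also have $\mathbb E\|\mu^*\|\ge\rho\,\mathbb E\|p\|_1/(BD)=\rho/2$. The error of an answer never exceeds $2\rho$, so its expectation is at most $\alpha+\rho/5$. Combining these bounds,
$$\mathbb E\langle\theta,\mu^*\rangle\ge\frac\rho2-\frac{2\rho}{50}-\frac\rho{100}-\frac\rho5=\frac\rho4.$$

A discarded block satisfies $\|\theta_b\|\le\frac{\sqrt B}{20}\|\theta_b\|^2$. So the discarded blocks contribute at most $\rho/20$ to $\langle\theta,\mu^*\rangle$. Thus $\mathbb E\langle\tilde\theta,\mu^*\rangle\ge\rho/5$, which is the claim. ∎

**Claim 5.3.** *In every round, the expected total score added to the users in $S$ is $2\,\mathbb E\langle\tilde\theta,p\rangle$.*

*Proof.* First let $p$ be uniform on $[-1,1]$, and let $c_1,\dots,c_s$ be independent signs with mean $p$. For any function $f$ of the signs, put $G(p)=\mathbb E[f\mid p]$. Differentiating the likelihood gives
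$$\mathbb E\Big[f\sum_i(c_i-p)\ \Big|\ p\Big]=(1-p^2)G'(p).$$
Integrating by parts yields $\mathbb E[f\sum_i(c_i-p)]=2\,\mathbb E[fp]$.

Now condition as at the end of Section 5.1. For one coordinate, condition also on $p$ and $c$ in all the other coordinates. Apply the identity with $f$ equal to that coordinate of $\tilde\theta$, using the signs of the active sampled users in its block. Sum over the coordinates. ∎

**Theorem 5.4.** *We have $n\ge\frac1{500}\min\{\sqrt{dk}/\rho,\ k/\rho^2\}$.*

*Proof.* A score increases by at most $40\sqrt{D/B}$ in one round, and it is frozen once it crosses the threshold. So every final score is at most $(100\sqrt k+40\sqrt D)/\sqrt B$. Claims 5.2 and 5.3 now give
$$\frac25\,k\sqrt{BD}\le n\pi\cdot\frac{100\sqrt k+40\sqrt D}{\sqrt B}=n\rho\,\big(100\sqrt k+40\sqrt D\big).$$
It follows that
$$n\ge\frac{\sqrt B}{350\rho}\min\{\sqrt{kD},\ k\}.$$
If $B=d$, then $D=1$ and the right side is $\sqrt{dk}/(350\rho)$. Otherwise $B\ge1/(2\rho^2)$ and $BD\ge d/2$, which gives the stated bound. ∎

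This completes the proof of Theorem 1.1.

## 6 Applications of Theorem 1.1

### 6.1 Strongly Convex Losses

**Theorem 6.1.** *Let $0<\sigma\le1/2$ and $0<\alpha\le10^{-6}\sigma$. Suppose that every loss is also $\sigma$-strongly convex. For failure probability $1/10$, the optimal sample size is*
$$\frac1{\sigma\alpha}+\min\left\{\frac k{\sigma\alpha},\ \sqrt{\frac{dk}{\sigma\alpha}}\right\}$$
*up to a factor of $\mathrm{polylog}(k/\alpha)$.*

*Proof.* For the upper bound we use restarts. Suppose that $\theta$ has error at most $E$, where $E\ge\alpha$. Initially any point of $\Theta$ qualifies with $E=2$. By strong convexity, the minimizer lies within distance $R=\sqrt{2E/\sigma}$ of $\theta$.

Ask the CM query with loss $\ell(\theta+R\phi;x)/R$ on the set $\{\phi:\|\phi\|\le1,\ \theta+R\phi\in\Theta\}$, with accuracy $\sqrt{\sigma\alpha/8}$. The resulting point has error at most $\sqrt{\alpha E}/2\le E/2$. So $O(\log(1/\alpha))$ such queries suffice for each problem, and Theorem 1.1 applies.

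For the lower bound, let $\alpha'=\sqrt{32\sigma\alpha}$. With accuracy parameter $\alpha'$, every query $v$ in Section 5 has a mean $\mu$ with $\|\mu\|\le100\alpha'\le\sigma$. Replace this query by the loss
$$\frac\sigma2\|\theta\|^2-\frac12\langle\theta,v(x)\rangle,$$
which is $1$-Lipschitz and $\sigma$-strongly convex on the unit ball. Its population minimizer is $\mu/(2\sigma)$, so an answer with error at most $\alpha$ satisfies $\|2\sigma\theta-\mu\|\le\alpha'/2$.

Normalizing $\theta$, or keeping it if it is zero, then answers the original query with error at most $\alpha'$. Hence $\Omega(N(k,d,\alpha'))$ samples are needed. ∎

### 6.2 Running Time and Discussion

Algorithm 2 needs its weights only at the sampled points. Each certificate in Algorithm 1 is an average of $O(\alpha^{-2})$ gradients, and it too is evaluated only at sampled points. Given subgradient and projection oracles, the total running time is therefore polynomial in $n$, $d$, $k$ and $1/\alpha$, with no dependence on $|\mathcal X|$.

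We have not optimized the logarithmic factors, and their true order remains open. Our lower bound uses an exponentially large universe, so it does not determine the complexity over small universes. It would also be interesting to find the optimal bounds for norms other than the Euclidean norm.
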